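\documentclass{amsart}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hF}{h^{\mathrm F}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

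\title[Exact dimensionality for arbitrary driving measures]{Exact dimensionality of hyperbolic stationary measures for arbitrary driving measures, and its failure in class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nu$ be any Borel probability measure with a logarithmic moment on the $C^{1+\alpha}$ diffeomorphisms of a closed manifold. We show that every ergodic $\nu$-stationary measure without zero Lyapunov exponents is exact dimensional and satisfies a Ledrappier--Young formula. In general, the upper and lower pointwise dimensions differ by at most the multiplicity of the zero exponent. The same holds in class $C^1$ when the Oseledets splitting is trivial or dominated. Without such a hypothesis the $C^1$ statement is false, already for two uniform contractions of a disc, and neither the H\"older modulus nor the order of the moment can be lowered.
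\end{abstract}

\maketitle

\section{Introduction}

Mukherjee \cite{Mukherjee} proved that an ergodic stationary measure of random $C^1$ diffeomorphisms is exact dimensional when its Lyapunov exponents are all equal and negative, whatever the driving measure. He asked whether this survives when there are several distinct negative exponents. For several exponents, the known theorems need both a H\"older continuous derivative and a discrete driving measure of finite entropy \cite{BRH,BrownLee}. We determine the role of each of these two assumptions. Discreteness and finite entropy can be removed entirely, for exponents of any sign. H\"older continuity cannot be removed, so the question has a negative answer in class $C^1$ and a positive one in every class $C^{1+\alpha}$.

\subsection{Setup and statement}
Throughout, $M$ is a closed Riemannian manifold of dimension $d_M$ with distance $d$. Distinct components are placed at a common distance exceeding their diameters. The lower and upper pointwise dimensions $\underline d_\mu(x)$ and $\overline d_\mu(x)$ of a probability measure $\mu$ are the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$. If both are almost everywhere equal to one constant $\dim(\mu)$, then $\mu$ is \emph{exact dimensional}.

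For $f\in G\coloneqq\Diff^1(M)$ put $[f]\coloneqq\sup_x\|D_xf\|\ge1$ and $\ell(f)\coloneqq\log[f]+\log[f^{-1}]$. We fix a Borel probability measure $\nu$ on $G$, the \emph{driving measure}, with $\ell\in L^1(\nu)$. We also fix an ergodic \emph{$\nu$-stationary} measure $\mu$, that is, an extreme point of the set of probability measures satisfying $\mu=\int f_*\mu\dd\nu(f)$. On $X\coloneqq G^\Z\times M$ let
\[
F\bigl((f_k)_k,x\bigr)\coloneqq\bigl((f_{k+1})_k,f_0(x)\bigr),
\]
and let $\PP$ be the $F$-invariant measure that projects to $\nu^{\otimes\N}\otimes\mu$. It is ergodic. For $z\in X$ we write $z_k\coloneqq F^kz$, we let $x_k\in M$ be the last coordinate of $z_k$, and we put $f^{(n)}\coloneqq f_{n-1}\circ\dots\circ f_0$.

Oseledets' theorem gives a finite set $\Lambda$ of Lyapunov exponents and an invariant splitting $T_{x_0}M=\bigoplus_{\lambda\in\Lambda}E_\lambda(z)$, with projections $\Pi_\lambda$ and multiplicities $m_\lambda\coloneqq\dim E_\lambda$. If $0\notin\Lambda$, we set $m_0\coloneqq0$ and call $\mu$ \emph{hyperbolic}. Two entropies enter the statement. The first is the \emph{fiber entropy} $h_\mu(\nu)$, the entropy of $(F,\PP)$ relative to the driving sequence. The second is the \emph{Furstenberg entropy}
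\[
\hF_\mu(\nu)\coloneqq\int_G\int_M\log\frac{\dd f_*\mu}{\dd\mu}\dd f_*\mu\dd\nu(f),
\]
read as $\infty$ unless $f_*\mu\ll\mu$ for $\nu$-almost every $f$. We consider two alternative hypotheses, where $\mathfrak m$ denotes the smallest singular value.
\begin{enumerate}
\item[(H)] For some $\alpha\in(0,1]$, $\nu$-almost every $f$ is $C^{1+\alpha}$, and the functions $\log^+\|f^{\pm1}\|_{C^{1+\alpha}}$ are $\nu$-integrable.
\item[(D)] Either $\Lambda$ is a single point, or $\nu$ has compact support in $G$ and the Oseledets splitting is dominated: there are $C,c>0$ such that almost surely all $\|\Pi_\lambda\|\le C$ and
\[
\|D_{x_0}f^{(n)}|E_{\lambda'}\|\le Ce^{-cn}\,\mathfrak m(D_{x_0}f^{(n)}|E_\lambda)\qquad(n\ge1,\ \lambda'<\lambda).
\]
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume \textup{(H)} or \textup{(D)}. There are numbers $\gamma_\lambda\in[0,m_\lambda]$, for $\lambda\in\Lambda\setminus\{0\}$, such that
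\begin{equation}\label{eq:LY}
\sum_{\lambda>0}\lambda\gamma_\lambda=h_\mu(\nu),\qquad
\sum_{\lambda<0}|\lambda|\gamma_\lambda=h_\mu(\nu)+\hF_\mu(\nu),
\end{equation}
and, for $\mu$-almost every $x$,
\begin{equation}\label{eq:dim}
\sum_{\lambda\ne0}\gamma_\lambda\le\underline d_\mu(x)\le\overline d_\mu(x)\le\sum_{\lambda\ne0}\gamma_\lambda+m_0.
\end{equation}
In particular, if $\mu$ is hyperbolic, then it is exact dimensional, with
\[
\dim(\mu)=\sum_\lambda\gamma_\lambda\qquad\text{and}\qquad \hF_\mu(\nu)=-\sum_\lambda\lambda\gamma_\lambda.
\]
\end{theorem}

The $\gamma_\lambda$ are the successive differences of the dimensions of conditional measures on pieces of the fast stable and unstable sets (Proposition~\ref{prop:stable}). The second theorem shows that a hypothesis such as (H) or (D) is needed.

\begin{theorem}\label{thm:example}
Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Phi(t)/t\to0$ as $t\to\infty$. There is a probability measure $\mu$ on $S^2$ with
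\[
\underline d_\mu(x)\le\tfrac9{37}<\tfrac14=\overline d_\mu(x)\qquad\text{for $\mu$-almost every }x,
\]
which is stationary and ergodic, with two negative exponents, for each of the following driving measures:
\begin{enumerate}
\item[(i)] $\nu=\frac12(\delta_{g_0}+\delta_{g_1})$, where $g_0,g_1\in\Diff^1(S^2)$ uniformly contract a disc carrying $\mu$ onto two disjoint subsets of itself;
\item[(ii)] a discrete measure $\nu'$ of finite Shannon entropy on $\Diff^\infty(S^2)$ for which $\ell(f)$ and $\Phi(\log^+\|f^{\pm1}\|_{C^2})$ are integrable.
\end{enumerate}
Moreover, some $C^1$ diffeomorphism of $S^3$ has a uniformly hyperbolic set carrying a Bernoulli measure that is not exact dimensional.
\end{theorem}

\subsection{Discussion}
For a single diffeomorphism, the formulas \eqref{eq:LY} and the upper bound in \eqref{eq:dim} are due to Ledrappier--Young \cite{LY}. Exact dimensionality of hyperbolic measures, conjectured by Eckmann and Ruelle, was proved by Young \cite{Young} on surfaces and by Barreira--Pesin--Schmeling \cite{BPS} in general. Liu--Xie \cite{LiuXie} treated the sample measures of random diffeomorphisms. Tong \cite{Tong} recently obtained the deterministic results in class $C^1$ under domination. The last assertion of Theorem~\ref{thm:example} shows that the Eckmann--Ruelle conjecture fails in class $C^1$ without domination. We know of no earlier example.

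For stationary measures, the earlier theorems concern conformal or affine iterated function systems and linear actions; see for instance \cite{FengHu,Feng,Rapaport,LL}. Three recent papers are closest to ours. The main theorem of \cite{Mukherjee} is the case of Theorem~\ref{thm:main} in which $\Lambda$ is one negative number. Brown--Rodriguez Hertz \cite{BRH} prove exact dimensionality along stable manifolds, hence for measures with only negative exponents, together with an entropy formula. Brown--Lee \cite{BrownLee} prove exact dimensionality of hyperbolic stationary measures. Both \cite{BRH} and \cite{BrownLee} assume, besides (H), that $\nu$ is discrete with finite Shannon entropy, and \cite[\S2.5]{BRH} asks whether this is needed. Theorem~\ref{thm:main} removes these two assumptions from the exact dimensionality statements. Since $\gamma_\lambda\le m_\lambda$, it also removes them from the Ruelle-type bound $\hF_\mu(\nu)\le\sum_{\lambda<0}m_\lambda|\lambda|$ of \cite{BRH}.

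The theorem has content for linear actions as well. Let $\nu$ be any probability measure on $\mathrm{SL}_d(\R)$ with $\int\log\|g\|\dd\nu<\infty$. The law of an unstable Oseledets partial flag is stationary and ergodic \cite[Theorem~2.1]{LL}. The action on the flag manifold satisfies (H), and each of its exponents is a matrix exponent minus a larger one. Hence this law is exact dimensional. Ledrappier--Lessa proved this for countably supported $\nu$ \cite[Theorem~2.2]{LL} and left the general case open.

Theorem~\ref{thm:main} is sharp in three respects. First, the gap $m_0$ in \eqref{eq:dim} is attained by Sadovskaya's smooth circle diffeomorphisms with $\underline d_\mu=0$ and $\overline d_\mu=1$ \cite{Sadovskaya}. Second, by Theorem~\ref{thm:example}(ii), the first moment of $\log\|f^{\pm1}\|_{C^{1+\alpha}}$ cannot be replaced by any sublinear moment. Third, let $\varpi$ be a concave modulus of continuity with $\log\varpi(r)/\log r\to0$ as $r\to0$. The $\varpi$-seminorm of $Df$ is at most $C[f]/\varpi(1/\|f\|_{C^2})$. So the choice $\Phi(t)=\log^+(1/\varpi(e^{-t}))$ shows that $\varpi$ cannot replace the H\"older modulus in (H).

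Independence of the maps plays no part in the proof. Appendix~\ref{app:base} records the resulting statement for skew products over any ergodic base.

\section*{Acknowledgments}
The division of entropy along a flag of stable partitions comes from \cite{LY}, and for Furstenberg entropy from \cite{LL,BRH}. The use of approximate independence of past and future comes from \cite{BPS}, and Lemma~\ref{lem:mane} is Ma\~n\'e's construction \cite{Mane}. Comparing likelihood ratios by the Borel--Cantelli lemma is a standard device of information theory \cite{Barron,AlgoetCover}. Tong \cite{Tong} uses a comparison of this kind for transverse entropy, in the same spirit as Lemma~\ref{lem:lower}. Section~\ref{sec:example} borrows the idea of Ma\~n\'e and Bochi \cite{Bochi} of exchanging non-dominated directions by many small perturbations.

\section{Proof}\label{sec:proof}

\subsection{Proof outline}
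When $\nu$ is not discrete, the past maps carry infinite information, so one cannot count words. We use only the \emph{mutual} information between the past and the present point. It turns out to be finite, and the usual entropy inequalities hold for it along almost every orbit up to sublinear errors.

Smoothness enters only through Lemma~\ref{lem:convex}: the logarithm of the distance between two nearby orbits is almost a convex function of time, with slopes in $\Lambda$. This yields nested stable partitions without any use of invariant manifolds or holonomies. We bound the dimension of their conditional measures from above by one entropy inequality, Lemma~\ref{lem:exchange}. We bound it from below by a supermartingale, which measures how well the present point, known to precision $e^{-n}$, predicts the past. Finally we combine the stable and unstable dimensions, using Lemma~\ref{lem:exchange} again for the upper bound and a second moment estimate for the lower bound.

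\subsection{Information along orbits}\label{sec:info}
We identify sub-$\sigma$-algebras of $(X,\PP)$, modulo null sets, with measurable partitions \cite{Rokhlin}. A random variable stands for the $\sigma$-algebra it generates. For a countable partition $\cQ$, let
\[
\ii(\cQ\mid\cC)(z)\coloneqq-\log\PP(\cQ(z)\mid\cC)(z),
\]
with integral $H(\cQ\mid\cC)$. The conditional mutual information $I(\cA;\cB\mid\cC)\in[0,\infty]$ is the relative entropy of the joint law of $(\cA,\cB,\cC)$ with respect to the coupling that makes $\cA$ and $\cB$ independent given $\cC$. When it is finite, we write $\ii(\cA;\cB\mid\cC)\in L^1(\PP)$ for the logarithm of the corresponding density.

We use the following standard facts \cite[Chapters 2 and 3]{Pinsker}. Both $I$ and $\ii$ are symmetric in $\cA,\cB$ and are unchanged when $\cA$ is replaced by $\cA\vee\cC$. The quantity $I$ is continuous along increasing sequences $\cA_n\uparrow\cA$. The chain rule
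\[
I(\cA;\cB\vee\cB'\mid\cC)=I(\cA;\cB\mid\cC)+I(\cA;\cB'\mid\cB\vee\cC)
\]
holds in $[0,\infty]$, and it holds almost surely for $\ii$ when the terms are finite. If $H(\cQ)<\infty$, then $\ii(\cQ;\cB\mid\cC)=\ii(\cQ\mid\cC)-\ii(\cQ\mid\cB\vee\cC)$.

For sequences of functions, write $a_n\lesssim b_n$ if $\limsup(a_n-b_n)/n\le0$ almost surely. By Markov's inequality and Borel--Cantelli,
\begin{equation}\label{eq:BC}
\sup_n\int e^{a_n}\dd\PP<\infty\quad\Longrightarrow\quad a_n\lesssim0.
\end{equation}
Let $\cQ_n$ be finite partitions, and let $\#_n(z)$ be the number of elements of $\cQ_n$ with positive probability given $\cC_n$. The functions $e^{-\ii(\cA_n;\cB_n\mid\cC_n)}$ and $e^{\ii(\cQ_n\mid\cC_n)}/\#_n$ have integral at most one. Thus, whenever the terms are defined,
\begin{equation}\label{eq:mono}
\ii(\cA_n;\cB_n\mid\cC_n)\gtrsim0,\qquad
\ii(\cQ_n\mid\cB_n\vee\cC_n)\lesssim\ii(\cQ_n\mid\cC_n)\lesssim\log\#_n.
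\end{equation}

Embed $M$ in a Euclidean space. Let $\cD_n$ be the partition of $M$ by a grid of side $ce^{-n}$, with $c$ chosen so that the cells have diameter at most $e^{-n}$. There are $O(e^{d_Mn})$ cells, and a ball of radius $e^{-n}$ meets boundedly many. We regard $\cD_n$ as a partition of $X$ through $x_0$.

Set $\cF_k\coloneqq\sigma(f_j:j\ge k)$, so that $x_0$ has law $\mu$ given $\cF_0$. The integrals $\int\mu(\overline B(x,e^{-n}))/\mu(\cD_n(x))\dd\mu$ are bounded, and their integrands are at least one. By \eqref{eq:BC}, almost surely
\begin{equation}\label{eq:cells}
\underline d_\mu(x_0)=\liminf_n\tfrac1n\ii(\cD_n\mid\cF_0),\qquad
\overline d_\mu(x_0)=\limsup_n\tfrac1n\ii(\cD_n\mid\cF_0).
\end{equation}

The next lemma is the pointwise form of a classical inequality. It takes the place of the counting of words.

\begin{lemma}\label{lem:exchange}
Let $\cA,\cB\supset\cC$ be $\sigma$-algebras, possibly depending on $n$, with $I(\cA;\cB\mid\cC)<\infty$. Then
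\[
\ii(\cD_n\mid\cC)\lesssim\ii(\cD_n\mid\cA)+\ii(\cD_n\mid\cB)+\ii(\cA;\cB\mid\cC).
\]
\end{lemma}
\begin{proof}
Expand $\ii(\cA;\cB\vee\cD_n\mid\cC)$ by the chain rule in both orders. This shows that the right side minus the left side equals $\ii(\cD_n\mid\cA\vee\cB)+\ii(\cA;\cB\mid\cC\vee\cD_n)$. Now apply \eqref{eq:mono}.
\end{proof}

By a \emph{filtration} we mean a sequence $\cA_k=F^{-k}\cA_0$ with $\cF_0\subset\cA_0\subset\cA_{-1}$. We put $\cA_{-\infty}\coloneqq\bigvee_k\cA_k$ and
\[
\hF(\cA)\coloneqq I(x_0;\cA_{-1}\mid\cA_0).
\]
Since $x_0$ has law $(f_{-1})_*\mu$ given $\cF_{-1}$, we have $\hF(\cF)=\hF_\mu(\nu)$.

For a partition $\cQ$ of finite entropy, let $\cQ_k\coloneqq F^{-k}\cQ$ and $\cQ_J\coloneqq\bigvee_{k\in J}\cQ_k$. For an invariant $\sigma$-algebra $\cE$, let
\[
h(\cQ\mid\cE)\coloneqq H(\cQ\mid\cQ_{(-\infty,-1]}\vee\cE)=\lim_m\tfrac1mH(\cQ_{[1,m]}\mid\cE).
\]
By definition, $h_\mu(\nu)=\sup_\cQ h(\cQ\mid\cF_{-\infty})$.

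\begin{lemma}\label{lem:add}
Let $\cA$ be a filtration, let $H(\cQ)<\infty$, and set $\cA^\cQ_k\coloneqq\cA_k\vee\cQ_{[k,\infty)}$.
\begin{enumerate}
\item[(i)] We have $\hF(\cA^\cQ)=\hF(\cA)+h(\cQ\mid\cA_{-\infty})$.
\item[(ii)] For $0\le m\le\infty$ set $\cB^-_m\coloneqq\cA_{-m}\vee\cQ_{[-m,0]}$ and $\cB^+_m\coloneqq\cA_0\vee\cQ_{[0,m]}$, and write $\cB_0\coloneqq\cB_0^\pm$. For both signs, $\frac1m\ii(\cB^\pm_m;\cB^\mp_\infty\mid\cB_0)\to0$ almost surely.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Invariance of $\PP$ and the chain rule give
\begin{align*}
I(\cQ_{[0,m]};\cA_{-1}\mid\cA_0)
&=H(\cQ_{[-1,m-1]}\mid\cA_{-1})-H(\cQ_{[0,m]}\mid\cA_{-1})\\
&=H(\cQ_{-1}\mid\cQ_{[0,m-1]}\vee\cA_{-1})-H(\cQ\mid\cQ_{[-m,-1]}\vee\cA_{-m-1}).
\end{align*}
The same holds for the filtration $\cA_k\vee x_k$, whose limit is the partition into points. Write $\cQ^+\coloneqq\cQ_{[0,\infty)}$ and
\[
H_1\coloneqq H(\cQ_{-1}\mid\cQ^+\vee\cA_{-1}),\qquad H_2\coloneqq H(\cQ_{-1}\mid\cQ^+\vee\cA_{-1}\vee x_0).
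\]
Since $\cA_{-1}\vee x_{-1}=\cA_{-1}\vee x_0$, letting $m\to\infty$ gives
\begin{equation}\label{eq:future}
I(\cQ^+;\cA_{-1}\mid\cA_0)=H_1-h(\cQ\mid\cA_{-\infty}),\qquad I(\cQ^+;\cA_{-1}\mid\cA_0\vee x_0)=H_2.
\end{equation}
Put $I_0\coloneqq I(x_0;\cA_{-1}\mid\cA_0\vee\cQ^+)$. The two expansions of $I(x_0\vee\cQ^+;\cA_{-1}\mid\cA_0)$ give
\[
\hF(\cA)+H_2=H_1-h(\cQ\mid\cA_{-\infty})+I_0.
\]
The chain rule also gives $\hF(\cA^\cQ)=I_0+H_1-H_2$. As $H_1$ and $H_2$ are finite, (i) follows.

(ii) Since $\cB^-_k=F^k\cB^+_k$, the chain rule gives
\[
\ii(\cB^\pm_m;\cB^\mp_\infty\mid\cB_0)=\sum_{k=0}^{m-1}\psi_k\circ F^{\pm k},\qquad
\psi_k\coloneqq\ii(\cB^\pm_1;\cB^\mp_\infty\mid\cB^\mp_k)=\log\frac{\rho_\infty}{\rho_k},
\]
where $\rho_k\coloneqq\exp\ii(\cB^\pm_1;\cB^\mp_k\mid\cB_0)$. These are defined because $I(\cB^\pm_1;\cB^\mp_\infty\mid\cB_0)\le2H(\cQ)$ by \eqref{eq:future}. Under the conditionally independent coupling $\PP'$, the sequence $\rho_k$ is a martingale closed by $\rho_\infty\in L\log L$. Hence $\psi_k\to0$ almost surely for $\PP$, and $\rho^*\coloneqq\sup_k\rho_k\in L^1(\PP')$ by Doob's inequality. Jensen's inequality gives
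\[
\int\log(\rho^*/\rho_\infty)\dd\PP\le\log\int\rho^*\dd\PP'<\infty.
\]
Stopping at the first $k$ with $\rho_k<t$ gives $\PP(\inf_k\rho_k<t)\le t$. Together these show that $\sup_k|\psi_k|\in L^1(\PP)$. The Maker--Breiman theorem \cite{Maker,Breiman} says that $\frac1m\sum_{k<m}\psi_k\circ F^{\pm k}\to0$ almost surely for any dominated sequence $\psi_k\to0$. This proves (ii).
\end{proof}

\subsection{Distances between nearby orbits}
Let $\Delta$ be the least gap between distinct points of $\Lambda\cup\{0\}$, with $\Delta\coloneqq1$ if $\Lambda=\{0\}$. Fix $0<\ep<\Delta/20$. An \emph{orbit} over $z$ is a sequence with $y_{k+1}=f_k(y_k)$. A function $\varphi$ on $X$ is \emph{tempered} if $\varphi(z_k)/k\to0$ almost surely as $|k|\to\infty$. By Birkhoff's theorem, this holds if $\varphi\circ F^N-\varphi$ is integrable for some $N\ge1$.

\begin{lemma}\label{lem:convex}
Assume \textup{(H)} or \textup{(D)}. There is a measurable $L:X\to[1,\infty)$ with $|L\circ F-L|\le\ep$ such that the following holds for almost every $z$. Let $J\subset\Z$ be an interval, and let $(y_k)$, $(y'_k)$ be distinct orbits with $y_k,y_k'\in\overline B(x_k,e^{-L(z_k)})$ for $k\in J$. Put
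\[
d_k\coloneqq d(y_k,y'_k),\qquad v_k\coloneqq\exp_{x_k}^{-1}y_k-\exp_{x_k}^{-1}y_k'.
\]
Then there is a nondecreasing sequence $(\sigma_k)_{k\in J}$ in $\Lambda$ such that, for $s\le t$ in $J$,
\begin{gather}
\Bigl|\log\frac{d_t}{d_s}-\sum_{k=s}^{t-1}\sigma_k\Bigr|\le\ep(t-s)+L(z_s),\label{eq:convex}\\
\|\Pi_{\sigma_s}v_s\|\ge e^{-L(z_s)}d_s.\label{eq:direction}
\end{gather}
\end{lemma}
\begin{proof}
It suffices to find a tempered $L_0\ge1$ for which the statement holds with $L_0$ in place of $L$, and with $\frac\ep2(t-s)+L_0(z_s)+L_0(z_t)$ on the right of \eqref{eq:convex}. Indeed, $L(z)\coloneqq\sup_k(2L_0(z_k)-\ep|k|)$ then works.

\emph{One block.} We shall choose an integer $N$, norms satisfying $|v|_z=\max_\lambda|\Pi_\lambda v|_z$, a radius $r(z)$, and a function $\xi\ge0$ with $\int\xi\dd\PP<\ep N/2$. The norms will be within a factor $C_1(z)\ge1$ of the Riemannian norm, and $\log C_1$ and $\log r$ will be tempered. Let $\lambda(v)$ be the largest $\lambda$ with $|v|_z=|\Pi_\lambda v|_z$. We require that, whenever $y_0,y_0'\in B(x_0,r(z))$,
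\begin{equation}\label{eq:block}
\lambda(v_0)\le\lambda(v_N),\qquad
N\lambda(v_0)-\xi(z)\le\log\frac{|v_N|}{|v_0|}\le N\lambda(v_N)+\xi(z).
\end{equation}
We always take $r(z)$ below a small constant times $\exp(-\sum_{0\le k<N}\ell(f_k))$. Then $v_k$ is defined and $|\log(\|v_k\|/d_k)|\le1$ for $0\le k\le N$.

Let $A\coloneqq D_{x_0}f^{(N)}$, and let $a_\lambda\le b_\lambda$ be its least and greatest expansion on $E_\lambda$ in the chosen norms. Suppose that, for some $\tau\in(0,1)$,
\begin{equation}\label{eq:linear}
|v_N-Av_0|\le\tau\,|v_0|\min_\lambda a_\lambda.
\end{equation}
Looking at the components of $v_N$ with indices $\lambda(v_0)$ and $\lambda(v_N)$, we get
\begin{equation}\label{eq:twosides}
(1-\tau)a_{\lambda(v_0)}\le|v_N|/|v_0|\le(1+\tau)b_{\lambda(v_N)}.
\end{equation}

Under (H), take $N=1$. The Oseledets--Pesin reduction theorem \cite[Theorem~S.2.10]{KH} gives norms with $\log C_1$ tempered and $e^{\lambda-\ep/8}\le a_\lambda\le b_\lambda\le e^{\lambda+\ep/8}$. Choose $\tau$ with $|\log(1\pm\tau)|\le\ep/8$. There is $C_2(z)\ge1$, with $\log C_2$ integrable, such that the derivative of $\exp_{x_1}^{-1}\circ f_0\circ\exp_{x_0}$ varies by at most $C_2r^\alpha$ on $B(0,r)$ for $r\le1/C_2$. So \eqref{eq:linear} holds for a radius $r(z)$ with tempered logarithm. Then \eqref{eq:twosides} gives the two estimates in \eqref{eq:block} with $\xi=\ep/4$. They force $\lambda(v_0)\le\lambda(v_N)$, as $\ep<\Delta$.

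Under (D), use the Riemannian norm on each $E_\lambda$ and take $\tau=1/10$. By the $L^1$ convergence in Kingman's theorem,
\[
\xi_0\coloneqq1+\max_\lambda\max\{|\log a_\lambda-N\lambda|,|\log b_\lambda-N\lambda|\}
\]
has integral $o(N)$. Fix $N$ so that this integral is less than $\ep N/4$ and $b_{\lambda'}\le a_\lambda/2$ whenever $\lambda'<\lambda$. For a compact $G_0\subset G$, equicontinuity gives a constant radius for which \eqref{eq:linear} holds whenever $f_0,\dots,f_{N-1}\in G_0$. On this event, \eqref{eq:twosides} gives \eqref{eq:block} with $\xi=\xi_0$. This settles the case of compact support. If $\Lambda=\{\lambda\}$, then off this event \eqref{eq:block} holds with $\xi=2+N|\lambda|+\sum_{0\le k<N}\ell(f_k)$. Since $\nu$ is tight, we can choose $G_0$ so that $\int\xi\dd\PP<\ep N/2$.

\emph{Many blocks.} Let $X'$ be the set where the forward $F^N$-average of $\xi$ is less than $\ep N/2$. It is $F^N$-invariant and has positive measure. Put
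\[
L_1\coloneqq\mathbf 1_{X'}\sup_{l\ge0}\sum_{j=0}^{l-1}\bigl(\xi\circ F^{jN}-\ep N/2\bigr).
\]
This function is finite, and it is tempered because $|L_1\circ F^N-L_1|\le\xi+\ep N$. Let $L_0(z)$ be a large constant plus
\[
\sum_{|k|\le N}\bigl(\ell(f_k)+|\log r(z_k)|+\log C_1(z_k)+L_1(z_k)\bigr).
\]
For almost every $z$, there is a residue class modulo $N$ of times $k$ with $z_k\in X'$. Let $k'$ denote the last time in this class with $k'\le k$, and set $\sigma_k\coloneqq\lambda(v_{k'})$. By the choice of $L_0$, \eqref{eq:block} applies at time $k'$ for every $k\in J$. So $(\sigma_k)$ is nondecreasing.

Sum \eqref{eq:block} over the blocks from $s'$ to $t'$. The values of $\xi$ add up to at most $\frac\ep2(t'-s')+L_1(z_{s'})$. The upper and lower sums of exponents differ by at most $N\diam\Lambda$. The remaining terms of $L_0(z_s)+L_0(z_t)$ cover the two incomplete blocks and the change of norms. This gives \eqref{eq:convex} in the required form.

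The bound \eqref{eq:direction} is clear if $s=s'$ or if $\Lambda$ is a point. In the remaining case, $\nu$ has compact support and the projections are bounded. After decreasing $r$, the vector $v_s$ differs from the image of $v_{s'}$ under the derivative by an arbitrarily small multiple of $\|v_{s'}\|$. That derivative and its inverse are bounded and preserve the splitting. So $\|\Pi_{\sigma_s}v_s\|/\|v_s\|$ is bounded below.
\end{proof}

Call a partition $\cP$ of $X$ \emph{$\ep$-adapted} if $H(\cP)<\infty$ and there are a function $L$ as in Lemma~\ref{lem:convex}, an invariant conull set $X_0$, and a set $Y$ of positive measure with the following property. Suppose that $z,z'\in X_0$ lie in one atom of $\cP_J$, where $J$ is an interval containing a visit of $z$ to $Y$, and that $f_k=f'_k$ whenever $k,k+1\in J$. Then
\[
d(x_k,x_k')\le e^{-L(z_k)}\qquad(k\in J).
\]
Refinements of finite entropy are again $\ep$-adapted. We shrink $X_0$ so that its points satisfy Lemma~\ref{lem:convex} and visit $Y$ infinitely often in both time directions.

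\begin{lemma}\label{lem:mane}
For any $L$ as in Lemma~\ref{lem:convex}, there is an $\ep$-adapted partition.
\end{lemma}
\begin{proof}
Choose $L^*$ so that $Y\coloneqq\{L\le L^*\}$ has positive measure. For $z\in Y$, let $R^-<0<R^+$ be the adjacent times of visits to $Y$, and put
\[
n(z)\coloneqq\Bigl\lceil L^*+\sum_{R^-\le k<R^+}(\ep+\ell(f_k))\Bigr\rceil.
\]
By Kac's formula, $n$ is integrable on $Y$. Let $\cP$ consist of $X\setminus Y$ and the sets $\{z\in Y:n(z)=j,\ x_0\in D\}$ with $D\in\cD_j$. It has finite entropy, because $n$ is integrable and $\log\#\cD_j=O(j)$. Given $k\in J$, let $t\in J$ be the nearest visit to $Y$. Then $d(x_t,x_t')\le e^{-n(z_t)}$, and hence $d(x_k,x'_k)\le e^{-L^*-\ep|k-t|}\le e^{-L(z_k)}$.
\end{proof}

\subsection{Stable partitions}
Fix an $\ep$-adapted $\cP$, and let $\cG\coloneqq\cF^\cP$. Write the negative exponents as $-\chi_1>\dots>-\chi_p$, where $p\ge0$, and put $\chi_0\coloneqq0$. We define equivalence relations on $X_0$. Write $z\sim_0z'$ if $z$ and $z'$ lie in one atom of $\cG_0$. For $1\le i\le p$, write $z\sim_iz'$ if moreover
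\[
\limsup_{k\to\infty}\tfrac1k\log d(x_k,x_k')<-\tfrac12(\chi_{i-1}+\chi_i).
\]
Write $z\sim_{p+1}z'$ if $z\sim_0z'$ and $x_0=x_0'$.

A compact set $K\subset X_0$ is \emph{regular} if $L$ is bounded on $K$ and each map $z\mapsto\cP(z_k)$ is locally constant on $K$. By Lusin's theorem, regular sets have measure arbitrarily close to one.

\begin{lemma}\label{lem:stable}
Let $z\sim_0z'$ and $d_k\coloneqq d(x_k,x_k')$.
\begin{enumerate}
\item[(a)] For $1\le i\le p$, we have $z\sim_iz'$ if and only if $d_k\le e^{-(\chi_i-\ep)k}$ for all $k\ge0$.
\item[(b)] For $0\le i\le p$, if $\limsup\frac1k\log d_k<-\chi_i-\ep$, then $z\sim_{i+1}z'$.
\item[(c)] For $1\le t\le k$, we have $\log d_t\le\frac tk\log d_k+2\ep t+2L(z)$.
\end{enumerate}
Furthermore, the classes of each $\sim_i$ form a measurable partition $\cW_0^i$.
\end{lemma}
\begin{proof}
We may assume $x_0\ne x_0'$. Apply Lemma~\ref{lem:convex} to $(x_k)$ and $(x_k')$ on $[0,\infty)$. The sequence $\sigma_k$ is eventually equal to some $\sigma\in\Lambda$, and $\limsup\frac1k\log d_k$ is within $\ep$ of $\sigma$. So, for $1\le i\le p$, we have $z\sim_iz'$ exactly when all $\sigma_k\le-\chi_i$. Together with \eqref{eq:convex} and $d_0\le e^{-L(z)}$, this gives (a) and (b). For (c), use \eqref{eq:convex} on $[0,t]$ and on $[0,k]$, the bound $d_0\le1$, and the inequality $\sum_{0\le s<t}\sigma_s\le\frac tk\sum_{0\le s<k}\sigma_s$.

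Let $K_l$ be increasing regular sets with conull union $X_1$. By (a) and the definitions, each $\sim_i$ is closed in $K_l\times K_l$. So, for $U$ in a countable base of the topology, the saturation of $K_l\cap\overline U$ in $X_1$ is $\sigma$-compact. These countably many saturated sets separate the classes, since each class meets $K_l$ in a compact set.
\end{proof}

We obtain filtrations $\cG=\cW^0\subset\cW^1\subset\dots\subset\cW^{p+1}$, which satisfy $\cW_0^{p+1}=\cG_0\vee x_0$ and $\cW^i_{-m}=\cW^i_0\vee\cG_{-m}$. For $i\le j$, set
\[
h_i\coloneqq\hF(\cW^i),\qquad\kappa_{i,j}\coloneqq I(\cW^j_0;\cW^i_{-1}\mid\cW^i_0).
\]
Then $h_{p+1}=0$, and the chain rule gives $h_i=\kappa_{i,j}+h_j$. Since $\cW^j_0\vee\cW^i_{-k}=\cW^j_{-k}$, it also gives, when $\kappa_{i,j}<\infty$,
\begin{equation}\label{eq:birkhoff}
\ii(\cW^j_0;\cW^i_{-m}\mid\cW^i_0)=\sum_{k=0}^{m-1}\ii(\cW^j_0;\cW^i_{-1}\mid\cW^i_0)\circ F^{-k}=m\kappa_{i,j}+o(m).
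\end{equation}

\subsection{Asymptotic estimates}\label{sec:asymptotic}
Put $t_j\coloneqq1/(\chi_j+5\ep)$ for $0\le j\le p$, and $t_{p+1}\coloneqq0$. The idea of the next lemma is that, for $k\le t_jn$, the cell $\cD_n(z)$ and the atom $\cG_{-k}(z)$ nearly determine $\cW^{j+1}_{-k}(z)$. The cell therefore carries a definite amount of information about each further step into the past.

\begin{lemma}\label{lem:lower}
For $0\le i\le p$ and $u\ge0$, almost surely
\[
\liminf_n\tfrac1n\ii(\cD_n\mid\cW^i_{-\lceil un\rceil})\ge\sum_{j=i}^p\kappa_{i,j+1}\cdot\operatorname{length}\bigl([t_{j+1},t_j]\cap[u,\infty)\bigr).
\]
The $\kappa_{i,j+1}$ are not assumed finite, and $\infty\cdot0=0$.
\end{lemma}
\begin{proof}
For $i\le j\le p$, fix a real number $\kappa_j'<\kappa_{i,j+1}$ and a finite $\cW_0^{j+1}$-measurable partition $\cQ^j$ with $I(\cQ^j;\cW^i_{-1}\mid\cW^i_0)>\kappa'_j$. For $Q\in\cQ^j$ and $\tau\in(0,1)$, put
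\[
R_Q\coloneqq\tau+(1-\tau)\min\Bigl\{\frac1\tau,\frac{\PP(Q\mid\cW^i_{-1})}{\PP(Q\mid\cW^i_0)}\Bigr\},
\]
with $0/0=1$. This function is $\cW^i_{-1}$-measurable and takes values in $[\tau,1/\tau]$. Its conditional expectation given $\cW^i_0$ is at most one.

Let $\varphi_j(z)\coloneqq\log R_{\cQ^j(z)}(z)$. As $\tau\to0$, it converges to $\ii(\cQ^j;\cW^i_{-1}\mid\cW^i_0)$ and is dominated by the absolute value of this limit. Fix $\tau$ so that $\int\varphi_j\dd\PP>\kappa_j'$ for all $j$. Next choose a regular set $K$ on which each $\cQ^j(\cdot)$ is locally constant and is constant on $\sim_{j+1}$-classes. Take $K$ so large that
\[
\widetilde\varphi_j\coloneqq\varphi_j-2\log(1/\tau)\mathbf 1_{X\setminus K}
\]
still has integral greater than $\kappa_j'$.

There is $k_0\ge1$ such that, for $k\ge k_0$ and $z,z'\in K$,
\begin{equation}\label{eq:predict}
z\sim_0z'\ \text{ and }\ d(x_k,x'_k)\le e^{-k/t_j}\quad\Longrightarrow\quad\cQ^j(z)=\cQ^j(z').
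\end{equation}
Otherwise, compactness gives a limit pair $z\sim_0z'$ in $K$ with $\cQ^j(z)\ne\cQ^j(z')$. By Lemma~\ref{lem:stable}(c), this pair satisfies $\log d(x_t,x_t')\le-(\chi_j+3\ep)t+2\sup_KL$ for all $t\ge1$. Then $z\sim_{j+1}z'$ by Lemma~\ref{lem:stable}(b), a contradiction.

Fix $n$, and consider the integers $k$ with $\max\{k_0,un\}\le k\le t_in$. Define $j=j(k)$ by $t_{j+1}n<k\le t_jn$. For $D\in\cD_n$, let $Q_k(D,z)$ be the first element $Q\in\cQ^j$ that maximizes
\[
\PP\bigl(D\cap F^k(K\cap Q)\mid\cW^i_{-k}\bigr)(z).
\]
Since $\diam D\le e^{-n}\le e^{-k/t_j}$, \eqref{eq:predict} shows that at most one of these probabilities is positive. Hence $Q_k(\cD_n(z),z)=\cQ^j(z_{-k})$ for almost every $z$ with $z_{-k}\in K$. Now set
\[
V_D(z)\coloneqq\prod_kR_{Q_k(D,z)}(z_{-k}).
\]
For fixed $D$, the $k$th factor is $\cW^i_{-k-1}$-measurable. Its conditional expectation given $\cW^i_{-k}$ is at most one, because $Q_k(D,\cdot)$ is $\cW^i_{-k}$-measurable. Therefore
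\[
\int\sum_{D\in\cD_n}\PP(D\mid\cW^i_{-\lceil un\rceil})\,V_D\dd\PP\le1.
\]
Keeping only the term $D=\cD_n(z)$ and applying \eqref{eq:BC}, we get
\[
\ii(\cD_n\mid\cW^i_{-\lceil un\rceil})(z)\gtrsim\log V_{\cD_n(z)}(z)\ge\sum_k\widetilde\varphi_{j(k)}(z_{-k}).
\]
Apply Birkhoff's theorem on each range $t_{j+1}n<k\le t_jn$, and let $\kappa_j'\uparrow\kappa_{i,j+1}$.
\end{proof}

\begin{lemma}\label{lem:entropy}
The numbers $h_i$ are finite and do not depend on $\ep$ or $\cP$. Moreover, $h_0=h_1=\hF_\mu(\nu)+h_\mu(\nu)$. In particular, $\kappa_{0,1}=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:mono}, $\ii(\cD_n\mid\cG_0)\lesssim d_Mn$. So Lemma~\ref{lem:lower} with $i=u=0$ gives $\kappa_{0,p+1}t_p\le d_M$ and $\kappa_{0,1}(t_0-t_1)\le d_M$. Since $t_0-t_1\ge1/(10\ep)$, we obtain
\begin{equation}\label{eq:center}
h_0<\infty,\qquad0\le h_0-h_1\le10d_M\ep.
\end{equation}
For $i\ge1$, Lemma~\ref{lem:stable}(a) shows that $\cW^i_{-\infty}$ is the partition into points. Replacing $\cP$ by $\cP\vee\cQ$ replaces $\cW^i$ by $(\cW^i)^\cQ$, and so leaves $h_i$ unchanged by Lemma~\ref{lem:add}(i). The definition of $\cW^i$ involves only $\cP$, and any two choices of $\cP$ have a common refinement. Hence $h_i$ is independent of all choices for $i\ge1$.

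By Lemma~\ref{lem:add}(i) again,
\[
h_1\le h_0=\hF_\mu(\nu)+h(\cP\mid\cF_{-\infty})\le\hF_\mu(\nu)+h_\mu(\nu).
\]
Applying \eqref{eq:center} to all refinements of $\cP$ of finite entropy shows that the right side is at most $h_1+10d_M\ep$. As $\ep$ is arbitrary, equality holds throughout.
\end{proof}

For $1\le i\le p$ we can now define $\gamma_{-\chi_i}\coloneqq(h_i-h_{i+1})/\chi_i\ge0$. Lemma~\ref{lem:entropy} gives the second identity in \eqref{eq:LY}.

\begin{proposition}\label{prop:stable}
For $1\le i\le p+1$, almost surely
\[
\lim_n\tfrac1n\ii(\cD_n\mid\cW^i_0)=\sum_{j=i}^p\gamma_{-\chi_j}.
\]
Thus the conditional laws of $x_0$ given $\cW_0^i$ are exact dimensional. Moreover, $\gamma_\lambda\le m_\lambda$ for every negative $\lambda\in\Lambda$.
\end{proposition}
\begin{proof}
The case $i=p+1$ is trivial. Let $i\le p$ and $m\coloneqq\lceil n/(\chi_i-\ep)\rceil$. By Lemma~\ref{lem:stable}(a), an atom of $\cW^i_{-m}$ meets boundedly many cells of $\cD_n$. So $\ii(\cD_n\mid\cW^i_{-m})\lesssim0$. Apply Lemma~\ref{lem:exchange} to $\cW^{i+1}_0,\cW^i_{-m}\supset\cW^i_0$. With \eqref{eq:birkhoff}, it gives
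\[
\ii(\cD_n\mid\cW^i_0)\lesssim\ii(\cD_n\mid\cW^{i+1}_0)+m(h_i-h_{i+1}).
\]
Iterating this gives an upper bound. Lemma~\ref{lem:lower} with $u=0$, summed by parts, gives a lower bound. Together they read
\begin{equation}\label{eq:sandwich}
n\sum_{j=i}^p\frac{h_j-h_{j+1}}{\chi_j+5\ep}\lesssim\ii(\cD_n\mid\cW^i_0)\lesssim n\sum_{j=i}^p\frac{h_j-h_{j+1}}{\chi_j-\ep}.
\end{equation}

To remove $\ep$ while keeping $\cP$ fixed, let $\cQ$ be $\ep'$-adapted with $\ep'<\ep$. Use the notation of Lemma~\ref{lem:add}(ii) with $\cA=\cW^i$. Then $\cB^+_\infty$ is the $i$th stable partition built from $\cP\vee\cQ$, so it satisfies \eqref{eq:sandwich} with $\ep'$. We have $\ii(\cD_n\mid\cW_0^i)\le\ii(\cQ\mid\cW^i_0)+\ii(\cD_n\mid\cB_0)$ and $\ii(\cD_n\mid\cB^-_m)\lesssim0$. So \eqref{eq:mono} and Lemmas~\ref{lem:exchange} and~\ref{lem:add}(ii) give
\[
\ii(\cD_n\mid\cB^+_\infty)\lesssim\ii(\cD_n\mid\cW^i_0)\lesssim\ii(\cD_n\mid\cB_0)\lesssim\ii(\cD_n\mid\cB^+_\infty).
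\]
Letting $\ep'\to0$ proves the limit. Exact dimensionality follows as in \eqref{eq:cells}.

Finally let $\lambda=-\chi_i$, put $u\coloneqq1/(\chi_i+\Delta/2)\in(t_{i+1},t_i)$, and redefine $m\coloneqq\lceil un\rceil$. The projection $Z\subset M$ of the atom $\cW^i_{-m}(z)$ lies within $e^{-(\chi_i-\ep)m}$ of $x_0$. Lemma~\ref{lem:convex} applies on $[-m,\infty)$ to the orbits of any two points of $Z$, and all $\sigma_k\le\lambda$. If $\sigma_0<\lambda$, then \eqref{eq:convex} on $[-m,0]$ gives
\[
d_0\le2e^{-(\chi_i+\Delta-\ep)m}<e^{-n}
\]
for large $n$. So, by \eqref{eq:direction}, the map $\Pi_\lambda\circ\exp_{x_0}^{-1}$ sends an $e^{-n}$-separated subset of $Z$ injectively to an $e^{-L(z)-n}$-separated subset of $E_\lambda$. It follows that $Z$ meets at most $C(z)\exp\bigl(m_\lambda(1-(\chi_i-\ep)u)n\bigr)$ cells. By \eqref{eq:mono} and Lemma~\ref{lem:lower},
\[
(h_i-h_{i+1})(t_i-u)\le m_\lambda\bigl(1-(\chi_i-\ep)u\bigr).
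\]
Letting $\ep\to0$ gives $h_i-h_{i+1}\le m_\lambda\chi_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}
Apart from identifying $\hF(\cF)$ and the law of $x_0$ given $\cF_0$, Sections~\ref{sec:info}--\ref{sec:asymptotic} used only the following facts about $\cF$:
\begin{equation}\label{eq:axioms}
\cF_k=F^{-k}\cF_0,\qquad\sigma(f_0)\subset\cF_0\subset\cF_{-1},\qquad\cF_{-\infty}\vee x_0\text{ separates points}.
\end{equation}
Also, (H) and (D) are preserved by time reversal. So those sections apply to $F^{-1}$, with fiber map $f_{-1}^{-1}$ and with the constant sequence $\cF_{-\infty}$ in place of $\cF$. For this system the exponents change sign, the Furstenberg entropy is zero, and the fiber entropy is still $h_\mu(\nu)$. We obtain numbers $\gamma_\lambda\in[0,m_\lambda]$ for $\lambda>0$, satisfying the first identity in \eqref{eq:LY}.

Let $L$ be the maximum of the functions that Lemma~\ref{lem:convex} gives for the two systems. Then Lemma~\ref{lem:mane} gives one partition $\cP$ adapted to both. Let $\cS\coloneqq\cW^1_0$, and let $\cU$ be the corresponding partition for $F^{-1}$. By Proposition~\ref{prop:stable},
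\begin{equation}\label{eq:su}
\tfrac1n\ii(\cD_n\mid\cS)\to\delta^s\coloneqq\sum_{\lambda<0}\gamma_\lambda,\qquad
\tfrac1n\ii(\cD_n\mid\cU)\to\delta^u\coloneqq\sum_{\lambda>0}\gamma_\lambda.
\end{equation}

\emph{Upper bound.} Let $m\coloneqq\lceil2n/\Delta\rceil$. Use the notation of Lemma~\ref{lem:add}(ii) with $\cA=\cF$ and $\cQ=\cP$. The partitions $\cG_0$ of the two systems are $\cB^+_\infty\subset\cS$ and $\cB^-_\infty\subset\cU$. Since $\kappa_{0,1}=0$ for both systems, \eqref{eq:birkhoff} gives
\[
\ii(\cS;\cB^-_m\mid\cB^+_\infty)=0=\ii(\cU;\cB^+_m\mid\cB^-_\infty).
\]
By the chain rule, \eqref{eq:mono}, and Lemma~\ref{lem:add}(ii), it follows that
\begin{align*}
\ii(\cS;\cB^-_m\mid\cB_0)&=\ii(\cB^+_\infty;\cB^-_m\mid\cB_0)\lesssim0,\\
\ii(\cU;\cB^+_m\mid\cB^-_m)&=\ii(\cB^-_\infty;\cB^+_m\mid\cB_0)-\ii(\cB^-_m;\cB^+_m\mid\cB_0)\lesssim0.
\end{align*}
Apply Lemma~\ref{lem:exchange} first to $\cS,\cB^-_m\supset\cB_0$, and then to $\cU,\ \cB^-_m\vee\cB^+_m\supset\cB^-_m$. This gives
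\begin{equation}\label{eq:upper}
\begin{aligned}
\ii(\cD_n\mid\cF_0)\lesssim\ii(\cD_n\mid\cB_0)&\lesssim\ii(\cD_n\mid\cS)+\ii(\cD_n\mid\cB^-_m)\\
&\lesssim\ii(\cD_n\mid\cS)+\ii(\cD_n\mid\cU)+\ii(\cD_n\mid\cB^-_m\vee\cB^+_m).
\end{aligned}
\end{equation}
For large $n$, the interval $[-m,m]$ contains a visit of $z$ to $Y$. Lemma~\ref{lem:convex} then applies on this interval to any two distinct orbits coming from the atom of $\cB^-_m\vee\cB^+_m$ at $z$. If $\sigma_0<0$, use \eqref{eq:convex} on $[-m,0]$, and if $\sigma_0>0$, use it on $[0,m]$. In either case
\[
d_0\le2e^{L(z)-(\Delta-\ep)m}<e^{-n}
\]
for large $n$. So points at distance at least $e^{-n}$ have $\sigma_0=0$. Projecting to $E_0$ and using \eqref{eq:direction} as before, we see that the atom meets at most $C(z)e^{m_0n}$ cells. Hence the last term in \eqref{eq:upper} is $\lesssim m_0n$. By \eqref{eq:cells} and \eqref{eq:su}, $\overline d_\mu\le\delta^s+\delta^u+m_0$ almost everywhere.

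\emph{Lower bound.} Fix real numbers $a<\delta^s$ and $b<\delta^u$. Up to a null set, $X$ is a countable union of sets $K$ of positive measure, each having constants $n_0,L^*,t,\Gamma$ with the following properties:
\begin{itemize}
\item on $K$, we have $\ii(\cD_n\mid\cS)\ge an$ and $\ii(\cD_n\mid\cU)\ge bn$ for all $n\ge n_0$;
\item on $K$, we have $L\le L^*$ and $\prod_{0\le k<t}[f_k]\le\Gamma$, where $e^{L^*-(\Delta-\ep)t}\le1/2$;
\item the projection of $K$ to $M$ has diameter at most $e^{-L^*-\ep t}/\Gamma$.
\end{itemize}
Fix one such $K$, contained in the conull sets used above. Consider two points of $K$ with different projections to $M$, and let $d_k$ be the distance between their orbits. If they lie in one atom of $\cS$, then all $\sigma_k<0$, and so $d_t\le d_0/2$. If they lie in one atom of $\cU$, then Lemma~\ref{lem:convex} applies on $(-\infty,t]$, and $d_k\le e^{-(\Delta-\ep)|k|}$ for $k\le0$. Letting $s\to-\infty$ in \eqref{eq:convex} shows that all $\sigma_k>0$, and so $d_t\ge2d_0$.

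Let $S$ and $U$ be atoms of $\cS$ and $\cU$ inside one atom of $\cF_0$, so that they share the map $f^{(t)}$. Suppose that two cells $D,D'\in\cD_n$ each meet both $S\cap K$ and $U\cap K$. Choose $y\in D$ and $y'\in D'$ in the projection of $S\cap K$. Choose $w\in D$ and $w'\in D'$ in the projection of $U\cap K$. Then
\[
2d(w,w')\le d(f^{(t)}w,f^{(t)}w')\le\tfrac12d(y,y')+2\Gamma e^{-n}\le\tfrac12d(w,w')+3\Gamma e^{-n}.
\]
So $d(w,w')\le2\Gamma e^{-n}$. The number of cells meeting both $S\cap K$ and $U\cap K$ is therefore at most a constant $C=C(\Gamma)$.

For $n\ge n_0$ and every cell $D$, we have $\PP(K\cap D\mid\cS)\le e^{-an}$ and $\PP(K\cap D\mid\cU)\le e^{-bn}$ almost surely. Thus, if $z$ and $z'$ are drawn independently from the conditional measure on an atom of $\cF_0$, then
\[
\sum_D\PP(K\cap D\mid\cS)(z)\,\PP(K\cap D\mid\cU)(z')\le Ce^{-(a+b)n}.
\]
Averaging over $z$ and $z'$ gives $\sum_D\PP(K\cap D\mid\cF_0)^2\le Ce^{-(a+b)n}$, and hence
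\[
\int_Ke^{(a+b)n}\,\PP(K\cap\cD_n(z)\mid\cF_0)(z)\dd\PP(z)\le C.
\]
By \eqref{eq:BC} and \eqref{eq:mono}, almost surely on $K$,
\[
(a+b)n\lesssim\ii(\cD_n\mid\cF_0\vee\{K,X\setminus K\})\lesssim\ii(\cD_n\mid\cF_0).
\]
So $\underline d_\mu\ge\delta^s+\delta^u$ almost everywhere by \eqref{eq:cells}. This completes the proof. \qed

\section{Counterexamples}\label{sec:example}

We perturb two affine contractions of the plane. One is conformal, and the other contracts the vertical direction more strongly than the horizontal one. Their attractor is a horizontal Cantor set. During long runs of the conformal map, we slowly turn the gaps of this set towards the vertical, but only in sparse ranges of scales. The turned gaps then shrink faster, while the derivative on the attractor does not change.

\subsection{The Cantor set}
Let $j_0\ge10$ be a large absolute constant. For $j\ge j_0$, choose increasing positive integers $T_j$ so large that $N_j\coloneqq2^{T_j+2j}$ satisfies
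\begin{equation}\label{eq:sparse}
N_{j+1}\ge jN_j,\qquad\Phi(jN_j)\le8^{-j}N_j.
\end{equation}
Put $\phi(l)\coloneqq\max_j(N_j-|l-2N_j|)^+$. This function is $1$-Lipschitz and vanishes outside the intervals $(N_j,3N_j)$.

We attach numbers $a(w)$ and $b(w)$ to each finite word $w$ in $\{0,1\}$. Set $a(0^t)\coloneqq1$ for $t\ge0$. If $w=0^t1w'$ with $|w'|=l$, set
\begin{equation}\label{eq:recursion}
a(w)\coloneqq(1-s)\,a(w')+s\min\{a(w'),2^{-\phi(l)}\}.
\end{equation}
Here $s\coloneqq\min\{1,(t-T_j)^+/j\}$ if $l\in[N_j,3N_j]$, and $s\coloneqq0$ if there is no such $j$. Then $a(1w)=a(w)$ and $a(0w)\le a(w)$. Next set
\[
b(\varnothing)\coloneqq1,\qquad b(0w)\coloneqq b(w),\qquad b(1w)\coloneqq\tfrac12(a(w)+b(w)).
\]
By induction, $0<a(w)\le b(w)\le1$. Finally let
\[
v(w)\coloneqq\bigl(a(w),\,b(w)-a(w)\bigr)\in\R^2,\qquad\eta(w)\coloneqq v(0w)-v(w).
\]
Note that $b(w)/\sqrt2\le\|v(w)\|\le b(w)$, and that $v(1w)=Av(w)$ with $A\coloneqq\operatorname{diag}(1,\frac12)$.

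\begin{lemma}\label{lem:words}
For every word $w$ and letter $i$, we have $\frac12\le b(wi)/b(w)\le2$. Moreover, $\eta(w)=0$ unless $w$ belongs to one of the finite sets
\[
W_j\coloneqq\{0^t1w':T_j\le t<T_j+j,\ N_j\le|w'|\le3N_j\},
\]
and $\|\eta(w)\|\le2b(w)/j$ for $w\in W_j$.
\end{lemma}
\begin{proof}
We first show that $a(wi)/a(w)\in[\frac12,2]$, by induction on $|w|$. If $w=0^t$, both values are one. Let $w=0^t1w'$ with $|w'|=l$. If $\phi(l)=\phi(l+1)=0$, the ratio equals $a(w'i)/a(w')$. Otherwise $l$ and $l+1$ lie in one interval $[N_j,3N_j]$, so $s$ is the same for $w$ and $wi$. The right side of \eqref{eq:recursion} is monotone and homogeneous in the pair $(a(w'),2^{-\phi(l)})$, and each entry changes by a factor in $[\frac12,2]$. This completes the induction. The bound for $b$ follows from its recursion and $b(0)=b(1)=1$.

We have $\eta(w)=(a(w)-a(0w))(-1,1)$. Passing from $w=0^t1w'$ to $0w$ changes $s$ only if $w\in W_j$ for some $j$, and then by $1/j$. In that case $a(w)-a(0w)\le a(w')/j\le b(1w')/j=b(w)/j$.
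\end{proof}

Define radii and centers by
\[
R(w)\coloneqq16^{-|w|}b(w),\qquad c(\varnothing)\coloneqq0,\qquad c(wi)\coloneqq c(w)+(2i-1)16^{-|w|}v(w),
\]
and let $B_w\coloneqq\overline B(c(w),3R(w))$. By Lemma~\ref{lem:words}, $R(w)/32\le R(wi)\le R(w)/8$. So $B_{w0}$ and $B_{w1}$ are disjoint subsets of $B(c(w),2R(w))$. For $\omega\in\{0,1\}^\N$, write $\omega|_n\coloneqq\omega_1\dots\omega_n$. The map
\[
\pi(\omega)\coloneqq\lim_nc(\omega|_n)=\sum_{n\ge0}(2\omega_{n+1}-1)16^{-n}v(\omega|_n)
\]
is a homeomorphism onto a Cantor set $K\subset\R^2\subset S^2$. Let $\mu$ be the image under $\pi$ of the uniform Bernoulli measure.

\begin{lemma}\label{lem:oscillate}
For $\mu$-almost every $x$, we have $\overline d_\mu(x)=1/4$ and $\underline d_\mu(x)\le9/37$.
\end{lemma}
\begin{proof}
Let $x=\pi(\omega)$ and $R_n\coloneqq R(\omega|_n)$. Then $B(x,R_n)\subset B_{\omega|_n}\subset B(x,6R_n)$ and $\mu(B_{\omega|_n})=2^{-n}$. As the ratios $R_n/R_{n+1}$ lie in $[8,32]$, the two pointwise dimensions are the lower and upper limits of
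\[
\frac n{4n-\log_2b(\omega|_n)}\le\frac14.
\]
For $n=N_j$, only values $\phi(l)\le N_{j-1}$ enter the recursion. So $b(\omega|_n)\ge a(\omega|_n)\ge2^{-N_{j-1}}$, and \eqref{eq:sparse} gives $\overline d_\mu(x)=1/4$.

Now write $N=N_j$ and take $n=3N$. For $N<k\le3N/2$, consider the event that $\omega_k=1$ and the preceding $T_j+j$ letters are zero. Any two of these events are disjoint or independent, and their probabilities sum to $2^{j-2}$. By Chebyshev's inequality, the probability that none occurs is at most $2^{2-j}$. So, almost surely, one of them occurs for every large $j$.

For such a $k$ we have $\phi(n-k)\ge N/2$. By \eqref{eq:recursion}, the suffix of $\omega|_n$ that starts at position $k-T_j-j>3N/4$ has $a\le2^{-N/2}$, and so do all longer suffixes. For any such suffix $w$,
\[
b(1w)-2^{-N/2}\le\tfrac12\bigl(b(w)-2^{-N/2}\bigr).
\]
By the law of large numbers, for large $j$ at least $N/3$ of the first $3N/4$ letters equal one. Hence $b(\omega|_n)\le2^{-N/2}+2^{-N/3}$, and $\underline d_\mu(x)\le1/(4+\frac19)=9/37$.
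\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
Fix a smooth $\beta:\R^2\to[0,1]$ that equals one on $B(0,2)$ and is supported in $B(0,3)$. Put $\beta_w(x)\coloneqq\beta((x-c(w))/R(w))$. Then $\beta_w(\pi(\omega))$ is one if $w$ is a prefix of $\omega$, and zero otherwise. The gradients of the $\beta_w$ are supported in the annuli $B_w\setminus B(c(w),2R(w))$, which are pairwise disjoint and miss $K$. Define the smooth maps
\[
\Theta_j\coloneqq\sum_{w\in W_j}16^{-|w|}(\beta_{w1}-\beta_{w0})\,\eta(w).
\]
Words in $W_j$ have length between $N_j$ and $4N_j-1$. So Lemma~\ref{lem:words} gives, with an absolute constant $C$,
\[
\|\Theta_j\|_\infty\le C\,16^{-N_j},\qquad\|D\Theta_j\|_\infty\le C/j,\qquad\|D^2\Theta_j\|_\infty\le C\,32^{4N_j}.
\]
The derivatives $D\Theta_j$ have disjoint supports. Therefore the maps $\Psi_J\coloneqq\mathrm{id}+\sum_{j\le J}\Theta_j$ converge in $C^1$ to a map $\Psi$. Taking $j_0\ge2C$, the derivatives of all these maps are within $\frac12$ of the identity. So they are diffeomorphisms. They are the identity outside $B(0,2)$, and their derivative is the identity on $K$.

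Let $S_0$ and $S_1$ be smooth diffeomorphisms of $S^2=\R^2\cup\{\infty\}$ that are given near $B_\varnothing$ by
\[
S_0(x)=(-1,0)+x/16,\qquad S_1(x)=(1,0)+Ax/16.
\]

(i) Put $g_0\coloneqq S_0\circ\Psi$ and $g_1\coloneqq S_1$. These maps contract $B_\varnothing$ onto disjoint subsets of itself. The identities $v(0w)=v(w)+\eta(w)$ and $v(1w)=Av(w)$ give
\[
g_i(\pi(\omega))=\pi(i\omega).
\]
So $\mu$ is stationary. By contraction it is the only stationary measure on $K$, and hence it is ergodic. On $K$ we have $Dg_0=\mathrm{Id}/16$ and $Dg_1=A/16$. So the exponents are $-4\log2$ and $-\frac92\log2$. Lemma~\ref{lem:oscillate} gives the pointwise dimensions.

(ii) For $t\ge0$, let $J(t)$ be the largest $j$ with $T_j<t$. If there is none, read $\Psi_{J(t)}=\mathrm{id}$ and $N_{J(t)}=0$. Set
\[
g'_t\coloneqq(S_0\circ\Psi_{J(t)})^t\circ S_1\in\Diff^\infty(S^2),\qquad\nu'\coloneqq\sum_{t\ge0}2^{-t-1}\delta_{g'_t}.
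\]
If $t'<t$ and $T_j\ge t$, then $\Theta_j$ vanishes at every point $\pi(0^{t'}1\omega)$. Thus $g_t'(\pi(\omega))=\pi(0^t1\omega)$. As in (i), $\mu$ is $\nu'$-stationary and ergodic, and its exponents are twice those above. The first derivatives of the maps $\Psi_J^{\pm1}$ are uniformly bounded. So the chain rule gives
\[
\ell(g'_t)\le C(t+1),\qquad\log^+\|(g'_t)^{\pm1}\|_{C^2}\le C(t+1)+CN_{J(t)}.
\]
Hence $\ell\in L^1(\nu')$, and the integral of $\Phi(\log^+\|f^{\pm1}\|_{C^2})$ is at most
\[
\sum_t2^{-t}\Phi(2C(t+1))+\sum_j2^{-T_j}\Phi(2CN_j).
\]
The first sum is finite since $\Phi$ is sublinear. The second is finite by \eqref{eq:sparse}, since $2^{-T_j}=4^j/N_j$.

For the last assertion, let $I_0\coloneqq[0,\frac13]$ and $I_1\coloneqq[\frac23,1]$. Take a smooth compactly supported $\zeta:\R\to[0,1]$ that equals one near $I_0$ and zero near $I_1$. Then
\[
(u,x)\mapsto\bigl(u,\,x+\zeta(u)(\Psi(x)-x)\bigr)
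\]
is a compactly supported $C^1$ diffeomorphism of $\R\times\R^2\subset S^3$. The affine maps $(u,x)\mapsto(3u-2i,S_i(x))$, defined near the disjoint cylinders $I_i\times B_\varnothing$, preserve orientation and have disjoint images. By the disc theorem, they are restrictions of one smooth diffeomorphism of $S^3$.

The composition of these two diffeomorphisms is $(u,x)\mapsto(3u-2i,g_i(x))$ near $I_i\times B_\varnothing$. The product of the middle-thirds Cantor set with $K$ is a uniformly hyperbolic set for it, on which it is conjugate to the full two-sided shift. The uniform Bernoulli measure there is the product of the Cantor measure with $\mu$. Its lower and upper pointwise dimensions are those of $\mu$ plus $\log2/\log3$, so they differ almost everywhere. \qed

\appendix

\section{Arbitrary ergodic bases}\label{app:base}

\subsection{Setting and statement}
Let $\widehat\theta$ be an ergodic measure-preserving map of a standard probability space $(\widehat\Omega,\widehat\nu)$. It need not be invertible or have finite entropy. Let $\omega\mapsto f_\omega\in G$ be measurable, and suppose that its law $\nu$ satisfies $\ell\in L^1(\nu)$. Let $\widehat\mu$ be an ergodic invariant measure of $(\omega,x)\mapsto(\widehat\theta\omega,f_\omega(x))$, with marginal $\widehat\nu$ and fiber measures $\widehat\mu_\omega$. As in \cite{BRH,Mukherjee}, the Furstenberg entropy $\hF(\widehat\mu)$ is the $\widehat\nu$-average of the relative entropy of $(f_\omega)_*\widehat\mu_\omega$ with respect to $\widehat\mu_{\widehat\theta\omega}$. The exponents, the fiber entropy $h(\widehat\mu)$, and domination refer to the natural extension.

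\begin{theorem}\label{thm:base}
Assume \textup{(H)} or \textup{(D)}. There are $\gamma_\lambda\in[0,m_\lambda]$, for $\lambda\in\Lambda\setminus\{0\}$, such that \eqref{eq:LY} holds with $h(\widehat\mu)$ and $\hF(\widehat\mu)$, and \eqref{eq:dim} holds for $\widehat\mu_\omega$ at $\widehat\mu$-almost every $(\omega,x)$. In particular, if $0\notin\Lambda$, then almost every $\widehat\mu_\omega$ is exact dimensional.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:base}}
Let $(X,\PP,F)$ be the natural extension. Write $(\omega_k,x_k)$ for the state at time $k$, and put $f_k\coloneqq f_{\omega_k}$ and $\cF_k\coloneqq\sigma(\omega_k)$. Then \eqref{eq:axioms} holds. The laws of $x_0$ given $\cF_0$ and $\cF_{-1}$ are $\widehat\mu_{\omega_0}$ and $(f_{-1})_*\widehat\mu_{\omega_{-1}}$. So $\hF(\cF)=\hF(\widehat\mu)$, and \eqref{eq:cells} holds for $\widehat\mu_{\omega_0}$. Give $X$ a Polish topology generating its Borel structure. In the definition of a regular set, require also that $\omega_0$ and all $x_k$ be continuous on it, as Lusin's theorem permits. For the reversed system, require this of all $\omega_k$. The rest of Section~\ref{sec:proof} applies unchanged. \qed

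\begin{thebibliography}{99}

\bibitem{AlgoetCover}
P.~H.~Algoet and T.~M.~Cover,
\emph{A sandwich proof of the Shannon--McMillan--Breiman theorem},
Ann. Probab. \textbf{16} (1988), 899--909.

\bibitem{BPS}
L.~Barreira, Ya.~Pesin, and J.~Schmeling,
\emph{Dimension and product structure of hyperbolic measures},
Ann. of Math. (2) \textbf{149} (1999), 755--783.

\bibitem{Barron}
A.~R.~Barron,
\emph{The strong ergodic theorem for densities: generalized Shannon--McMillan--Breiman theorem},
Ann. Probab. \textbf{13} (1985), 1292--1303.

\bibitem{Bochi}
J.~Bochi,
\emph{Genericity of zero Lyapunov exponents},
Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem{Breiman}
L.~Breiman,
\emph{The individual ergodic theorem of information theory},
Ann. Math. Statist. \textbf{28} (1957), 809--811.

\bibitem{BrownLee}
A.~Brown and H.~Lee,
\emph{Exact dimensionality of hyperbolic stationary measures},
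preprint, arXiv:2611.41830, 2026.

\bibitem{BRH}
A.~Brown and F.~Rodriguez Hertz,
\emph{Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures},
preprint, arXiv:2611.41798, 2026.

\bibitem{Feng}
D.-J.~Feng,
\emph{Dimension of invariant measures for affine iterated function systems},
Duke Math. J. \textbf{172} (2023), 701--774.

\bibitem{FengHu}
D.-J.~Feng and H.~Hu,
\emph{Dimension theory of iterated function systems},
Comm. Pure Appl. Math. \textbf{62} (2009), 1435--1500.

\bibitem{KH}
A.~Katok and B.~Hasselblatt,
\emph{Introduction to the Modern Theory of Dynamical Systems},
with a supplement by A.~Katok and L.~Mendoza, Cambridge Univ. Press, 1995.

\bibitem{LL}
F.~Ledrappier and P.~Lessa,
\emph{Exact dimension of dynamical stationary measures},
J. Mod. Dyn. \textbf{20} (2024), 679--715.

\bibitem{LY}
F.~Ledrappier and L.-S.~Young,
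\emph{The metric entropy of diffeomorphisms. Parts I and II},
Ann. of Math. (2) \textbf{122} (1985), 509--539 and 540--574.

\bibitem{LiuXie}
P.-D.~Liu and J.-S.~Xie,
\emph{Dimension of hyperbolic measures of random diffeomorphisms},
Trans. Amer. Math. Soc. \textbf{358} (2006), 3751--3780.

\bibitem{Maker}
P.~T.~Maker,
\emph{The ergodic theorem for a sequence of functions},
Duke Math. J. \textbf{6} (1940), 27--30.

\bibitem{Mane}
R.~Ma\~n\'e,
\emph{A proof of Pesin's formula},
Ergodic Theory Dynam. Systems \textbf{1} (1981), 95--102.

\bibitem{Mukherjee}
S.~Mukherjee,
\emph{Exact dimensionality of stationary measures for random diffeomorphisms with all Lyapunov exponents equal and negative},
preprint, arXiv:2609.10538, 2026.

\bibitem{Pinsker}
M.~S.~Pinsker,
\emph{Information and Information Stability of Random Variables and Processes},
Holden-Day, San Francisco, 1964.

\bibitem{Rapaport}
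A.~Rapaport,
\emph{Exact dimensionality and Ledrappier--Young formula for the Furstenberg measure},
Trans. Amer. Math. Soc. \textbf{374} (2021), 5225--5268.

\bibitem{Rokhlin}
V.~A.~Rokhlin,
\emph{Lectures on the entropy theory of measure-preserving transformations},
Russian Math. Surveys \textbf{22} (1967), no.~5, 1--52.

\bibitem{Sadovskaya}
V.~Sadovskaya,
\emph{Dimensional characteristics of invariant measures for circle diffeomorphisms},
Ergodic Theory Dynam. Systems \textbf{29} (2009), 1979--1992.

\bibitem{Tong}
Y.~Tong,
\emph{Ledrappier--Young entropy formula for $C^1$ diffeomorphisms with dominated splitting. Part 3: full formula with arbitrary multiplicities},
preprint, arXiv:2610.31086, 2026.

\bibitem{Young}
L.-S.~Young,
\emph{Dimension, entropy and Lyapunov exponents},
Ergodic Theory Dynam. Systems \textbf{2} (1982), 109--124.

\end{thebibliography}
\end{document}
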